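\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\pf}{\noindent {\bf Proof of the Lemma.}\ }
\newcommand{\done}{\ \ \ \ $\blacksquare$\bigskip}

\begin{document}

\begin{center}
{\bf ZEROS OF FORMS IN MANY $(\log B)^{1+\epsilon}$-SMOOTH VARIABLES}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip30pt

\centerline{\bf Abstract}

\noindent With the help of Bourgain's sum-product estimate for arbitrary moduli,
we prove the expected asymptotic formula for the number of zeros of a system of
forms in many variables, when each variable is a $(\log B)^\kappa$-smooth integer
in $[1,B]$ and $\kappa>1$ is any fixed number. Such a formula was known only for
large $\kappa$, and it cannot hold for $\kappa\le1$.

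\vskip30pt

\section*{I. Introduction}

Let $S(B,y)$ be the set of positive integers $\le B$ with no prime factor greater
than $y$, and let $\Psi(B,y)$ be its size. Lagarias and Soundararajan \cite{ls}
asked how smooth the solutions of $x_1+x_2=x_3$ can be. Under the Generalized
Riemann Hypothesis they counted the solutions in $S(B,(\log B)^\kappa)$ for
$\kappa>8$. Harper \cite{harper} did so unconditionally for large $\kappa$, and
Drappeau and Shao \cite{ds} treated Waring's problem, again for large $\kappa$.
For general forms, the recent preprint \cite{friable} gives an analogue of Birch's
theorem \cite{birch} in the range $(\log B)^A\le y\le B$, with $A$ sufficiently
large.

This leaves open whether Birch's theorem holds for every $\kappa>1$. The set
$S(B,(\log B)^\kappa)$ has $B^{1-1/\kappa+o(1)}$ elements, so the results above
concern sets of size nearly $B$. When $\kappa$ is close to $1$ the size is a small
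power of $B$, and one can no longer afford to compare a sum over smooth numbers
with a sum over an interval. Our substitute for that comparison is the following
consequence of the sum-product theorem \cite{bourgain}, stated as in
\cite[Lemma 1]{bg}. As usual, $e(t)=e^{2\pi it}$.

\begin{theorem}[Bourgain] \label{sp}
For every $\gamma>0$ there exist $\epsilon,\tau>0$ and an integer $k\geq 1$ with the
following property. Let $q$ be any modulus, and let $A_1,\dots,A_k\subseteq\Z/q\Z$
satisfy $|A_i|>q^\gamma$. Suppose that for each divisor $q_1>q^\epsilon$ of $q$,
every class modulo $q_1$ contains fewer than $q_1^{-\gamma}|A_i|$ elements of $A_i$.
Then, for $(b,q)=1$,
$$
\sum_{x_1\in A_1}\cdots\sum_{x_k\in A_k}e(bx_1\cdots x_k/q)\ \ll_\gamma\
q^{-\tau}|A_1|\cdots|A_k|.
$$
\end{theorem}

By the {\it rank} of a form in $n$ variables we mean the codimension in
${\mathbb C}^n$ of the set where its gradient vanishes. Thus a nonsingular form has
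rank $n$. Our result answers the question above.

\begin{theorem} \label{main}
For every $\kappa>1$ and all integers $d\ge2$, $R\ge1$, there is a number
$n_0=n_0(\kappa,d,R)$ with the following property. Let
$F_1,\dots,F_R\in\Z[x_1,\dots,x_n]$ be forms of degree $d$, all of whose nontrivial
rational linear combinations have rank at least $n_0$. Put $y=(\log B)^\kappa$.
Then, as $B\to\infty$,
$$
\#\{x\in S(B,y)^n\ :\ F_1(x)=\cdots=F_R(x)=0\}\ =\
({\mathfrak c}+o(1))\,\frac{\Psi(B,y)^n}{B^{Rd}},
$$
where ${\mathfrak c}={\mathfrak c}_\infty\prod_p{\mathfrak c}_p$ is an absolutely
convergent product of local densities. If the system has a nonsingular zero in
$(0,\infty)^n$ and in every ${\mathbb Q}_p^n$, then ${\mathfrak c}>0$.
\end{theorem}

\noindent {\bf Comments.} The local densities are as follows. Put
$\sigma=1-1/\kappa$. Let $\mu_\infty$ be the measure $\sigma t^{\sigma-1}dt$ on
$(0,1]$. Let $\mu_p$ be the measure on $\Z_p$ which spreads the mass
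$(1-p^{-\sigma})p^{-j\sigma}$ uniformly over $p^j\Z_p^\times$, for each $j\ge0$. The
image of $\mu_v^n$ under $F=(F_1,\dots,F_R)$ has a continuous density, and
${\mathfrak c}_v$ is its value at $0$.

The range of $\kappa$ is best possible. If $\kappa\le1$ then $\Psi(B,y)=B^{o(1)}$, so
$\Psi(B,y)^nB^{-Rd}$ tends to $0$, and no integer can be asymptotic to a positive
multiple of it. For the same reason $n_0$ must tend to infinity as $\kappa\to1$. We do
not compute $n_0$. For large $\kappa$ the rank condition in \cite{friable}, which is
of order $d2^d$, is far better than ours.

For $n$ large, the zeros which are multiples of a vector of height at most $B^{1/2}$
are negligible, since there are at most $B\,\Psi(B^{1/2},y)^n$ of them. Applying the
theorem with a slightly smaller $\kappa$, we see that a system of large enough rank,
with local zeros as above, has infinitely many primitive zeros $x$ all of whose
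coordinates are $(\log\max_i x_i)^\kappa$-smooth.

Several ideas in the proof come from earlier work. For prime moduli, Croot
\cite{croot} used a sum-product theorem to show that bounded sums from a thin
multiplicative set reach every residue class. The iteration in Lemma \ref{mean} is of
the type used by Vaughan \cite{vaughan}. The replacement of a system of forms by a
regular one is due to Schmidt \cite{schmidt}, and was used for prime variables by
Cook and Magyar \cite{cm}. Gowers and Karam \cite{gk} used disjoint sets of variables
to study polynomials on subsets of finite fields. Lemma \ref{dichotomy} is a variant
of a theorem of Karam \cite{karam}, and we prove it by a device of Draisma
\cite{draisma}. Finally, we obtain the convergence of the singular series and
integral from a Weyl-type bound, in the spirit of Biggs and Brandes \cite{bb}.

\vskip30pt

\section*{II. Proof of Theorem \ref{main}}

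We begin by reducing the theorem to one exponential sum estimate. Implied constants
may depend on the forms and on all fixed parameters, but not on any real frequency.
Exponents never depend on the forms or on $n$.

We use the following standard facts. For fixed $\lambda>1$,
\begin{equation}\label{size}
\Psi(x,(\log x)^\lambda)\ =\ x^{1-1/\lambda+o(1)}.
\end{equation}
By \cite[Theorems 1 and 2]{ht}, for $B^{1/2}\le x\le B^{1+\kappa}$ we have
$$
\Psi(x,y)\ \asymp\ (\log B\log y)^{-1/2}\min_{s>0}\ x^s\prod_{p\le y}(1-p^{-s})^{-1},
$$
with the minimum attained at $s=\sigma+o(1)$. Inserting the value of $s$ belonging to
$x=B$ gives
\begin{equation}\label{scale}
\Psi(tB,y)\ \ll\ t^{\sigma+o(1)}\Psi(B,y)\qquad(B^{-1/2}\le t\le B^\kappa).
\end{equation}
For fixed $t>0$ we also have $\Psi(tB,y)\sim t^\sigma\Psi(B,y)$, by
\cite[Theorem 3]{ht}. For fixed $t$ and $q$, the elements of $S(tB,y)$ prime to $q$
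are asymptotically equidistributed among the reduced classes modulo $q$, by
\cite{granville}.

Let $X,X_1,\dots,X_n$ be independent and uniform on $S(B,y)$. Fix $q$, an integer $g$
composed of primes dividing $q$, and $0<t\le1$. By the last two facts, the probability
that $X\le tB$ and that $X/g$ is an integer in a given reduced class modulo $q$ tends to
$(t/g)^\sigma\varphi(q)^{-1}\prod_{p|q}(1-p^{-\sigma})$. Hence the law of $(X/B,X)$ in
$\R\times\prod_p\Z_p$ tends to $\mu_\infty\times\prod_p\mu_p$.

For real $\alpha$ and $Y\ge1$, put
$$
Q_Y(\alpha)\ =\ \min_{q\ge1}\,(q+Y\|q\alpha\|).
$$
This is increasing in $Y$, and is at most $2\sqrt Y$ by Dirichlet's theorem. For
integers $m\ne0$ and for $1\le Y'\le Y$, the definition gives
\begin{equation}\label{heights}
\begin{gathered}
Q_Y(\alpha+\beta)\le Q_Y(\alpha)Q_Y(\beta),\qquad
Q_Y(\alpha)\le (Y/Y')\,Q_{Y'}(\alpha),\\
|m|^{-1}Q_Y(\alpha)\le Q_Y(m\alpha)\le|m|\,Q_Y(\alpha).
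\end{gathered}
\end{equation}
The set of $\alpha\in[0,1]$ with $Q_Y(\alpha)\le T$ has measure at most $2T^2/Y$, and so
\begin{equation}\label{tail}
\int_{\{\alpha\in[0,1]:\ Q_Y(\alpha)\ge T\}}Q_Y(\alpha)^{-3}\,d\alpha\ \ll\ \frac1{TY}
\qquad(T\ge1).
\end{equation}
The estimate that we need is
\begin{equation}\label{key}
f(\alpha):=\E\,e(\alpha\cdot F(X_1,\dots,X_n))\ \ll\
\prod_{i=1}^RQ_{B^d}(\alpha_i)^{-3}\qquad(\alpha\in\R^R).
\end{equation}

Assume (\ref{key}) for the moment. For fixed $\rho\in({\mathbb Q}/\Z)^R$ and
$\eta\in\R^R$ we have $f(\rho+\eta/B^d)\to G(\rho)I(\eta)$, where $G$ and $I$ are the
Fourier transforms of the images of $\prod_p\mu_p^n$ and $\mu_\infty^n$ under $F$. If
$\rho_i$ has denominator $q_i$, then $Q_{B^d}(\rho_i+\eta_i/B^d)=q_i(1+|\eta_i|)$ for
large $B$. So (\ref{key}) gives $G(\rho)\ll\prod q_i^{-3}$ and
$I(\eta)\ll\prod(1+|\eta_i|)^{-3}$.

For fixed $T$ and large $B$, the part of $(\R/\Z)^R$ where all $Q_{B^d}(\alpha_i)\le T$
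is the disjoint union of the finitely many boxes given by $q_i(1+|\eta_i|)\le T$. On
these we use bounded convergence. The integral of $|f|$ over the rest is
$O(T^{-1}B^{-Rd})$, by (\ref{tail}). Letting $B\to\infty$ and then $T\to\infty$, we get
$$
B^{Rd}\int_{[0,1]^R}f(\alpha)\,d\alpha\ \longrightarrow\
\sum_\rho G(\rho)\int_{\R^R}I(\eta)\,d\eta\ =\ {\mathfrak c}_\infty\prod_p{\mathfrak c}_p.
$$
The last step, and the continuity of the densities, follow from Fourier inversion and
the multiplicativity of $G$. This is the asymptotic formula. Since $\sigma<1$, each
$\mu_v$ is at least a positive multiple of Haar measure on $(0,1]$ or $\Z_p$. A
nonsingular zero can be scaled into $(0,1)^n$ or $\Z_p^n$, and then the implicit
function theorem gives ${\mathfrak c}_v>0$. As $\sum_p|{\mathfrak c}_p-1|<\infty$, the
assertion that ${\mathfrak c}>0$ follows as well.
\bigskip

The rest of the paper proves (\ref{key}). We start with three general lemmas. The first
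lets us remove a phase whose frequency is close to a rational with small denominator.

\begin{lemma}\label{expand}
Let $P\in\Z[t_1,\dots,t_w]$ have bounded degree, let $T_1,\dots,T_w,Y\ge1$, and suppose
that $P(T_1u_1,\dots,T_wu_w)$ has coefficients $O(Y)$. For each real $\beta$ there is a
complex measure $\nu$ on $\R^w$, of total variation $O(Q_Y(\beta)^{2w+1})$, such that
$e(\beta P(t))=\int e(\xi\cdot t)\,d\nu(\xi)$ for all $t\in\Z^w$ with $|t_j|\le T_j$.
\end{lemma}

\pf Put $Q=Q_Y(\beta)$, and write $\beta=b/q+\eta$ with $q\le Q$ and $|\eta|Y\le Q$. The
periodic function $e(bP(t)/q)$ is a sum of $q^w$ linear phases, with coefficients of
modulus at most $1$. Next, multiply $e(\eta P(T_1u_1,\dots,T_wu_w))$ by a fixed smooth
cutoff equal to $1$ on $[-1,1]^w$. The derivatives of the product of order at most $w+1$
are $O(Q^{w+1})$, so its Fourier transform has $L^1$ norm $O(Q^{w+1})$. Now multiply the
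two expansions. \done

Call a random vector {\it positive definite} if its Fourier transform is nonnegative.
The difference of two independent copies of a random vector is an example. A
{\it triangular variable of length $Y$} is the difference of two independent uniform
elements of $\Z\cap[1,Y]$.

\begin{lemma}\label{triangular}
Let $r\le d$, and let $H_1,\dots,H_r$ be independent triangular variables of lengths
$Y_1,\dots,Y_r$. Put $Y=Y_1\cdots Y_r$, and suppose that each $Y_j\ge Y^{1/d}$. Then
$\E\,e(\beta H_1\cdots H_r)\ll Q_Y(\beta)^{-c_0}$, where $c_0=c_0(d)>0$.
\end{lemma}

\pf Suppose that the expectation is at least $\delta$, where $0<\delta<1/2$. We must
show that $Q_Y(\beta)\le\delta^{-O(1)}$. As $Q_Y(\beta)\le2\sqrt Y$, we may assume that
every $Y_j$ exceeds a large power of $1/\delta$. Under this assumption alone we use
induction on $r$. If $r=1$, the expectation is $O((Y_1\|\beta\|)^{-2})$, which suffices.

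If $r>1$, there are $\gg\delta Y_r$ values $1\le h\le Y_r$ for which the expectation
given $H_r=h$ is at least $\delta/2$. By induction and the pigeonhole principle, there is
$q\le\delta^{-O(1)}$ such that $\|q\beta h\|\le\delta^{-O(1)}Y_r/Y$ for at least
$\delta^{O(1)}Y_r$ of these values. We finish by applying Vinogradov's lemma
\cite[Lemma 3.2]{gt} to $\alpha=q\beta$. It states that if $\|\alpha h\|\le\epsilon$ for
at least $\delta'L$ integers $h\in[1,L]$, where $4\epsilon\le\delta'<1/2$, then
$\|q'\alpha\|\ll\epsilon\,\delta'^{-O(1)}/L$ for some $1\le q'\ll\delta'^{-O(1)}$. \done

\begin{lemma}\label{holder}
Let $r\ge2$, and let $\xi_1,\dots,\xi_r$ be independent random integer vectors of fixed
dimensions. Suppose that $\xi_j$ lies in a box $\Omega_j$, centred at $0$ and with sides
at least $1$. Let $Z_j$ be a sum of $k$ copies of $\xi_j$ minus a sum of $k$ more, all
copies being independent, and suppose that $Z_j$ takes each value with probability at
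most $L/{\rm vol}(\Omega_j)$. Let $W_1,\dots,W_r$ be independent positive definite
integer vectors, with $W_j$ in a bounded dilate of $\Omega_j$. Then, for any real
multilinear form $T$,
$$
\big|\E\,e(T(\xi_1,\dots,\xi_r))\,b_1\cdots b_r\big|^{(2k)^r}\ \ll\
L^r\,\E\,e(T(W_1,\dots,W_r)),
$$
whenever $b_j$ is a function of $(\xi_i)_{i\ne j}$ with $|b_j|\le1$.
\end{lemma}

\pf Apply H\"older's inequality with exponent $2k$, keeping the average over $\xi_1$
inside. This removes $b_1$, replaces $\xi_1$ by $Z_1$ in $T$, and replaces each other $b_j$
by a bounded function that still does not involve $\xi_j$. Doing the same for
$\xi_2,\dots,\xi_r$ bounds the left side by $\E\,e(T(Z_1,\dots,Z_r))$.

The function $g(u)=\E\,e(T(u,Z_2,\dots,Z_r))$ is nonnegative, because $Z_2$ is positive
definite. Let $Z'$ be independent and uniform on the integer points of a large fixed
dilate of $\Omega_1$. Then $Z'+W_1$ takes each integer value in $2k\Omega_1$ with
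probability $\gg1/{\rm vol}(\Omega_1)$, and so
$$
\E\,g(Z_1)\ \ll\ L\,\E\,g(Z'+W_1)\ \le\ L\,\E\,g(W_1).
$$
The second inequality holds because $\E\,e(\ell(W_1))\ge0$ and $|\E\,e(\ell(Z'))|\le1$ for
every linear form $\ell$. Replace $Z_2,\dots,Z_r$ in turn in the same way. \done

We now estimate sums over smooth numbers in one variable. Define $\lambda\in(1,\kappa)$
by $1-1/\lambda=\sigma/2$. In the next four lemmas $N\to\infty$ and
\begin{equation}\label{range}
(\log N)^\lambda\ \le\ z\ \le\ (\log N)^{O(1)}.
\end{equation}
The exponents in these lemmas do not depend on the $O(1)$. We write $A\lesssim A'$ for
$|A|\le N^{o(1)}A'$, and we put $\theta=1-\log\log N/\log z\ge\sigma/2$. By (\ref{size})
and monotonicity,
$$
\Psi(U,z)\ =\ U^\theta N^{o(1)}\qquad(1\le U\le N^2).
$$
If $N$ is replaced by a number in $[N^c,N]$, with $c>0$ fixed, then (\ref{range}) still
holds and $\theta$ changes by $o(1)$. So each lemma may be used at these smaller scales.

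\begin{lemma}\label{factor}
Let $k$ be fixed, let $1\le U\le N^{1/k}$, and let $|\phi|\le1$. Then
$$
\sum_{x\in S(N,z)}\phi(x)\ \lesssim\ U^{k\theta}+
\max\Big|\sum_{v\in A_0}\sum_{u_1\in A_1}\cdots\sum_{u_k\in A_k}\phi(u_1\cdots u_kv)\Big|,
$$
where the maximum is over $A_0\subseteq S(N/U^k,z)$ and $A_1,\dots,A_k\subseteq S(zU,z)$.
\end{lemma}

\pf List the prime factors of $x$ in increasing order. Let $u_1$ be the shortest initial
product exceeding $U$, let $u_2$ be the shortest such product of the remaining primes,
and so on. Let $v$ be what is left after $k$ steps. This succeeds unless $x\le(zU)^k$,
and the exceptions contribute $\lesssim U^{k\theta}$.

Fix the largest prime factor of each $u_i$, in one of at most $z^k\lesssim1$ ways. The
only condition that now links the variables is $u_1\cdots u_kv\le N$. Fourier inversion of
a trapezoidal function of $\log m$ gives $1_{m\le N}=\int m^{it}d\nu(t)$ for all positive
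integers $m$, where $\nu$ has total variation $O(\log N)$. This separates the variables.
Lastly, each weight $u^{it}$ is an integral of indicator functions of sets, against a
measure of total variation at most $4$. \done

\begin{lemma}\label{modq}
Let $1\le a\le d$. There are $c_1,\tau_1\in(0,1)$ such that, for $q\le N^{c_1}$ and
$(b,q)=1$,
$$
\sum_{x\in S(N,z)}e(bx^a/q)\ \lesssim\ N^\theta q^{-\tau_1}.
$$
\end{lemma}

\pf Take $\epsilon,\tau,k$ from Theorem \ref{sp} with $\gamma=\sigma/(16a)$. We may assume
that $\epsilon<1$. Put $c_1=1/(2k)$. Since a loss of $N^{o(1)}$ is allowed, it is enough to
treat $q\ge N^\eta$ for each fixed $\eta>0$, with $\tau_1$ independent of $\eta$.

Write $x=gx'$, where $g$ is composed of primes dividing $q$, and $(x',q)=1$. By Rankin's
trick there are $N^{o(1)}$ possible values $g\le N$. Those with $g>q^{1/(2a)}$ contribute
$\lesssim N^\theta q^{-\theta/(2a)}$. For each other $g$, the fraction $bg^a/q$ has reduced
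denominator $q'\ge q^{1/2}$. Put $Y=q'^{1/(2a)}$, apply Lemma \ref{factor} to the sum over
$x'$ with $U=Y/z$, and fix $v$. The term $U^{k\theta}\le N^{\theta/4}$ is acceptable. It
remains to show that
\begin{equation}\label{multi}
\sum_{u_1\in A_1}\cdots\sum_{u_k\in A_k}e(b'u_1^a\cdots u_k^a/q')\ \lesssim\
Y^{k\theta}\,q'^{-\min(\tau,\epsilon\gamma)},
\end{equation}
where $(b',q')=1$ and the sets $A_i\subseteq S(Y,z)$ consist of integers prime to $q$.

This is trivial if some $|A_i|\le Y^\theta q'^{-\epsilon\gamma}$, so suppose otherwise. Then
$|A_i|>q'^\gamma$, because $\theta/(2a)\ge4\gamma$. The $a$th powers of the elements of $A_i$
are less than $q'$, and so are distinct modulo $q'$.

Let $q_1>q'^\epsilon$ divide $q'$, and put $Y_1=q_1^{1/(2a)}$. Each $u\in A_i$ can be written
as $u'u''$ with $u'\le Y_1$ and $u''\in S(zY/Y_1,z)$. Given $u''$ and the class of $u^a$ modulo
$q_1$, the number $u'$ is determined, since $u'^a<q_1$. So the number of $u\in A_i$ with $u^a$
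in a given class is
$$
\lesssim\ (Y/Y_1)^\theta\ \le\ |A_i|\,q'^{\epsilon\gamma}q_1^{-4\gamma}\ \le\ |A_i|\,q_1^{-3\gamma}.
$$
For large $N$, Theorem \ref{sp} therefore applies to the sets of $a$th powers, and it gives
(\ref{multi}). \done

Lemma \ref{modq} only concerns small moduli. By iterating it we obtain a nearly optimal
count for an equation over the integers.

\begin{lemma}\label{mean}
Let $1\le a\le d$ and $\epsilon>0$, and put $h(\alpha)=\sum_{x\in S(N,z)}e(\alpha x^a)$. There
is $k$ such that $\int_0^1|h|^{2k}\lesssim N^{2k\theta-a+\epsilon}$.
\end{lemma}

\pf Suppose that $k\ge2a/\sigma$, and that $\int|h|^{2k}\lesssim N^{2k\theta-a+\Delta}$
throughout the range (\ref{range}), where $\Delta\ge0$. This is trivially so with $\Delta=a$.
Fix $l$ with $2l\tau_1\ge1$, and put $c=c_1/(2a)$. We show that $(k,\Delta)$ can be replaced by
$(k+l,(1-c)\Delta)$. A bounded number of such steps proves the lemma.

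Put $M=N^c$. To each $x\in S(N,z)$ with $x>M$ assign a divisor $m\in(M,zM]$, and let $h_m$ be
the part of $h$ belonging to $m$. There are $\lesssim M^\theta$ values of $m$, so
$$
|h|^{2k}\ \lesssim\ M^{2k\theta}+M^{(2k-1)\theta}\sum_m|h_m|^{2k}.
$$
The first term is at most $N^{2k\theta-a}$, which is acceptable. The integral
$\int|h|^{2l}|h_m|^{2k}$ is at most the number of solutions of
$$
\sum_{i=1}^l(x_i^a-x_{l+i}^a)\ =\ m^a\sum_{j=1}^k(v_j^a-v_{k+j}^a),
\qquad x_i\in S(N,z),\quad v_j\in S(N/M,z).
$$
Put $q=m^a\le N^{c_1}$. By Lemma \ref{modq}, the number of choices of the $x_i$ for which $q$
divides the left side is
$$
\frac1q\sum_{b=1}^q|h(b/q)|^{2l}\ \lesssim\ \frac{N^{2l\theta}}q\sum_{q'|q}q'^{1-2l\tau_1}
\ \lesssim\ N^{2l\theta}M^{-a}.
$$
For each of these, the hypothesis at the scale $N/M$ leaves
$\lesssim(N/M)^{2k\theta-a+\Delta}$ choices of the $v_j$. Altogether
$\int|h|^{2k+2l}\lesssim N^{(2k+2l)\theta-a}(N/M)^\Delta$, as required. \done

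\begin{lemma}\label{minor}
For every $\delta>0$ there is $\tau>0$ such that, if
$\max_{a\le d}Q_{N^a}(\alpha_a)\ge N^\delta$, then
$$
\sum_{x\in S(N,z)}e(\alpha_1x+\cdots+\alpha_dx^d)\ \ll\ N^{-\tau}\Psi(N,z).
$$
\end{lemma}

\pf We use induction on the number of nonzero coefficients, for all $\delta$ at once. All
the exponents $\delta,\tau$ may be taken less than $1$. Let $a$ be the degree. Choose
$U=N^\eta$ with $0<\eta\le1/2$ fixed, and put $V=N/U$. By Lemma \ref{factor}, it is enough to
save a power of $N$ in
$$
\Sigma\ =\ \Big|\E\,b(u)b'(v)\,e\Big(\sum_i\alpha_iu^iv^i\Big)\Big|,
$$
where $u$ and $v$ are independent and uniform on $S(zU,z)$ and $S(V,z)$, and $|b|,|b'|\le1$.
By (\ref{heights}),
\begin{equation}\label{rescale}
Q_{V^i}(m\alpha_i)\ \ge\ N^{-2d\eta-o(1)}Q_{N^i}(\alpha_i)
\qquad\text{for integers }0<|m|\lesssim U^i.
\end{equation}

If there is only one coefficient, take $\eta=1/2$. Apply Lemma \ref{holder} to $u^a$ and $v^a$,
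with triangular variables of lengths $(zU)^a$ and $V^a$. Lemma \ref{mean} allows
$L=N^\epsilon$ for any fixed $\epsilon>0$, with a suitable $k$. Lemma \ref{triangular} then
gives $\Sigma^{4k^2}\ll N^{2\epsilon-c_0\delta}$, and we take $\epsilon=c_0\delta/4$.

Now suppose that there are at least two coefficients. First assume that
$Q_{N^a}(\alpha_a)<N^{\delta'}$, where $\delta'<\delta$ is to be chosen. Then
$Q_{N^j}(\alpha_j)\ge N^\delta$ for some $j<a$. Take $\eta=\delta/(10d)$. By Lemma \ref{expand} we
may absorb $e(\alpha_au^av^a)$ into $b$ and $b'$, at the cost of a factor
$\lesssim N^{5\delta'}$. The Cauchy-Schwarz inequality gives
$$
\Sigma^2\ \lesssim\ N^{10\delta'}\Big(U^{-\theta}+\max_{u\ne u'}
\Big|\E_v\,e\Big(\sum_{i<a}\alpha_i(u^i-u'^i)v^i\Big)\Big|\Big).
$$
By (\ref{rescale}) and the induction hypothesis for $\delta/2$, the bracket saves a power of
$N$ that does not depend on $\delta'$. This settles the present case, once $\delta'$ is fixed
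small enough.

Next assume that $Q_{N^a}(\alpha_a)\ge N^{\delta'}$. Let $\tau'$ be the exponent given by the
induction hypothesis for $\delta'/2$, and take $\eta=\min(\delta',\tau')/(10d)$. Choose $j<a$
with $\alpha_j\ne0$. Take $k$ from Lemma \ref{mean} with $\epsilon=1/2$. Let
$s_i=u_1^i+\cdots+u_k^i$, where the $u_l$ are independent copies of $u$, and let $(s_i')$ be an
independent copy of $(s_i)$. By H\"older's inequality,
$$
\Sigma^{2k}\ \le\ \E_v\Big|\E_{u_1,\dots,u_k}b(u_1)\cdots b(u_k)\,
e\Big(\sum_i\alpha_is_iv^i\Big)\Big|^2.
$$
Split the inner average according to the value of $s_j$. There are $\lesssim U^j$ values, so
the Cauchy-Schwarz inequality gives
$$
\Sigma^{2k}\ \lesssim\ U^j\,\E\,1_{s_j=s_j'}
\Big|\E_v\,e\Big(\sum_{i\ne j}\alpha_i(s_i-s_i')v^i\Big)\Big|.
$$
By Lemma \ref{mean}, the event $s_a=s_a'$ has probability $\lesssim U^{-a+1/2}$. Outside this
event the average over $v$ is $O(V^{-\tau'})$, by (\ref{rescale}) and induction. Hence
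$\Sigma^{2k}\lesssim U^{-1/2}+U^dV^{-\tau'}$, which saves a power of $N$. \done

We return to the variable $X$, uniform on $S(B,y)$. We need a bound that loses no factor
$B^{o(1)}$, and we get it by using Lemma \ref{minor} at a scale chosen according to the
frequencies.

\begin{lemma}\label{weyl}
There is $\tau_2=\tau_2(\kappa,d)>0$ such that, for all real $\alpha_1,\dots,\alpha_d$,
$$
\E\,e(\alpha_1X+\cdots+\alpha_dX^d)\ \ll\ Q^{-\tau_2},\qquad
\text{where }Q=\max_{a\le d}Q_{B^a}(\alpha_a).
$$
\end{lemma}

\pf We may assume that $Q$ is large, and then so is $B$. In this proof $o(1)$ refers to
$Q\to\infty$. If $Q\ge B^{1/20}$, use Lemma \ref{minor} with $N=B$ and $z=y$. Otherwise put
$N=Q^5\le B^{1/4}$. Choose $a$ attaining the maximum, and write $\alpha_a=b/q+\eta$ with
$q+qB^a|\eta|=Q$. By minimality, $(b,q)=1$.

By (\ref{scale}) we may discard the $x\in S(B,y)$ with $x\le B/N$. For each other $x$, list the
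prime factors in decreasing order. Let $w$ be the shortest initial product exceeding $B/N$, and
let $z$ be its least prime factor. Then $B/N<w\le zB/N$. For a given $w$, the cofactor $x/w$
runs over the whole of $S(B/w,z)$. Put $z_0=(\log N)^\lambda$ and $z_1=(\log N)^{2\kappa}$. We
discard three kinds of $w$.

(i) Suppose that $z<z_0$. By (\ref{size}) and (\ref{scale}), the number of such $x$ is at most
$$
\Psi(N,z_0)\,\Psi(z_0B/N,y)\ \le\ N^{-\sigma/2+o(1)}\Psi(B,y).
$$

(ii) Suppose that $z>z_1$, so that $z_1<y$. Then $x$ is the product of an integer less than $N$
and an element of the set $D$ of integers $\le B$ with all prime factors in $(z_1,y]$. The
products of elements of $D$ and of $S(N^{4\kappa},z_1)$ are distinct, and so
$$
|D|\ \le\ \frac{\Psi(BN^{4\kappa},y)}{\Psi(N^{4\kappa},z_1)}\ \le\
\frac{N^{4\kappa-4+o(1)}}{N^{4\kappa-2}}\,\Psi(B,y).
$$
The number of such $x$ is therefore at most $N^{-1+o(1)}\Psi(B,y)$.

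(iii) Suppose that $(q,w^a)>Q^{1/2}$. Then $x$ is a multiple of a divisor of $q$ exceeding
$Q^{1/(2d)}$. By (\ref{scale}) and the divisor bound, the number of such $x$ is at most
$Q^{-\sigma/(2d)+o(1)}\Psi(B,y)$.

For each remaining $w$ put $N'=B/w$. Then $N/z_1\le N'<N$, and the pair $N',z$ satisfies
(\ref{range}). Write $\alpha'=\alpha_aw^a$, and let $b'/q'$ be $bw^a/q$ in lowest terms. We have
$$
q'+N'^a|q'\alpha'-b'|\ =\ Q/(q,w^a)\ \in\ [Q^{1/2},Q].
$$
If also $q''+N'^a|q''\alpha'-b''|\le Q$, then $|q''b'-q'b''|\le2Q^2/N'<1$, so $(q'',b'')$ is a
multiple of $(q',b')$. It follows that $Q_{N'^a}(\alpha')\ge Q^{1/2}\ge N'^{1/10}$. Lemma
\ref{minor} now saves a fixed power of $Q$ in the sum over $x/w\in S(N',z)$. Summing over $w$
completes the proof. \done

Fix $k$ with $2k\tau_2\ge3d$. Let $Z$ be a sum of $k$ copies of $(X,X^2,\dots,X^d)$ minus a sum of
$k$ more, all independent. Fourier inversion, Lemma \ref{weyl} and (\ref{tail}) give
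\begin{equation}\label{flat}
\max_u\,{\mathbb P}(Z=u)\ \ll\ \prod_{a=1}^d\int_0^1Q_{B^a}(\alpha)^{-3}d\alpha
\ \ll\ \prod_{a=1}^dB^{-a}.
\end{equation}
\bigskip

We now pass to forms in many variables. Say that a form $P$ has {\it shape} $(a_1,\dots,a_r)$,
where $a_1\ge\cdots\ge a_r\ge1$, if each of its monomials is $x_{i_1}^{a_1}\cdots x_{i_r}^{a_r}$
for some distinct $i_1,\dots,i_r$. We call $r$ the {\it width}. Every form is a sum of boundedly
many components, one of each shape.

Let ${\bf e}_1,\dots,{\bf e}_n$ be the standard basis. To a form $P$ of the above shape we attach
an $r$-linear form $P^*$. For distinct indices, $P^*({\bf e}_{i_1},\dots,{\bf e}_{i_r})$ is the
coefficient of $x_{i_1}^{a_1}\cdots x_{i_r}^{a_r}$ in $P$, and for other indices it is $0$.

Let $P_1,\dots,P_s$ be integer forms of one shape, of width $r$. If $r=1$, call this family
{\it $M$-rich} if there are $M$ disjoint sets of $s$ variables, on each of which the coefficient
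matrix of the $P_j$ is nonsingular. If $r\ge2$, call it {\it $M$-rich} if for each $j$ the
following holds. There are disjoint sets $V_1,\dots,V_r\subseteq\{1,\dots,n\}$, each of size at
most $sM^{r-1}$, integer vectors $v_{t,1},\dots,v_{t,M}$ supported on $V_t$, and an integer
$m\ne0$, such that
\begin{equation}\label{rich}
P_{j'}^*(v_{1,l_1},\dots,v_{r,l_r})\ =\
\begin{cases}m,&\text{if $j'=j$ and $l_1=\cdots=l_r$;}\\ 0,&\text{otherwise.}\end{cases}
\end{equation}

\begin{lemma}\label{dichotomy}
Suppose that $P_1,\dots,P_s$ have degree $d'$, where $2\le d'\le d$, and are not $M$-rich. Then
some nontrivial rational combination of them is the sum of a rational polynomial in
$O_{s,M,d}(1)$ rational forms of degree less than $d'$, and a rational form of degree $d'$ whose
components have width less than $r$.
\end{lemma}

\pf If $r=1$, take a maximal collection of disjoint sets of $s$ variables with nonsingular
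coefficient matrix. On the other variables the coefficient matrix has rank less than $s$. So
some nontrivial combination involves fewer than $sM$ variables, as required.

Let $r\ge2$, and put $D=sM^{r-1}$. Call a system $v=(v_{t,l})_{t\le r,\,l\le D}$ of rational
vectors {\it separated} if there are disjoint sets $V_1,\dots,V_r$ with $v_{t,l}$ supported on
$V_t$. Attach to it the array
$$
A(v)\ =\ \big(P_j^*(v_{1,l_1},\dots,v_{r,l_r})\big)_{j,l_1,\dots,l_r}.
$$
If a polynomial $g$ of degree at most $D$ is nonzero at $A(v)$ for some separated $v$, then we can
take $v$ integral and all $|V_t|\le D$. Indeed, $g(A(v))$ is then a nonzero polynomial in the
permitted entries of $v$, of degree at most $D$ in the entries belonging to each $t$. Choose one
of its monomials, set the entries not occurring in it to zero, and give the others suitable
integer values.

Let $\Delta$ be the $D\times D$ determinant formed from the array, with rows indexed by
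$(j,l_1,\dots,l_{r-1})$, where $l_1,\dots,l_{r-1}\le M$, and columns indexed by $l_r$. If
$\Delta(A(v))\ne0$ for some separated $v$, choose $v$ as in the last paragraph. By Cramer's rule
we can then replace the $v_{r,l}$ by integer combinations of them so that (\ref{rich}) holds, for
any given $j$. This contradicts the hypothesis. So $\Delta$ vanishes on all the arrays $A(v)$.

Let $g$ be a nonzero rational polynomial of least degree that vanishes on all these arrays. Then
$1\le\deg g\le D$. By minimality some partial derivative of $g$, say with respect to the entry
$(j_0,l_1,\dots,l_r)$, is nonzero at some $A(v)$. We may assume that $v$ is supported on a set $U$
of at most $rD$ indices.

Take distinct $i_1,\dots,i_r\notin U$, and add $\epsilon_t{\bf e}_{i_t}$ to $v_{t,l_t}$ for each
$t$. The system is still separated, so $g$ vanishes on the new array, identically in the
$\epsilon_t$. The array has changed by $\sum_JE_J\prod_{t\in J}\epsilon_t$, where $J$ runs over the
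nonempty subsets of $\{1,\dots,r\}$, and the array $E_J$ depends only on $i_J=(i_t)_{t\in J}$.
Taking the coefficient of $\epsilon_1\cdots\epsilon_r$ in Taylor's formula, we get
$$
\sum_j\gamma_jP_j^*({\bf e}_{i_1},\dots,{\bf e}_{i_r})\ =\
\sum_\ell\phi_\ell(i_{J_\ell})\,\psi_\ell(i_{J_\ell^c}).
$$
Here $\gamma_j$ is the partial derivative of $g$ at $A(v)$ with respect to the entry
$(j,l_1,\dots,l_r)$, so that $\gamma_{j_0}\ne0$. The right side has $O_{s,M,d}(1)$ terms, the
functions $\phi_\ell,\psi_\ell$ take rational values, and each $J_\ell$ is nonempty and proper.

Multiply by $x_{i_1}^{a_1}\cdots x_{i_r}^{a_r}$, and sum over distinct $i_1,\dots,i_r\notin U$. The
left side becomes a positive multiple of $\sum\gamma_jP_j$, apart from terms $x_uL_u$ with $u\in U$
and $\deg L_u=d'-1$. Each term on the right becomes a product of two forms of lower degree, minus
monomials in which some index is repeated. These monomials have width less than $r$. \done

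\begin{lemma}\label{system}
For all $s$ and $K$ there is $M_0=M_0(s,K,\kappa,d)$ with the following property. Let
$P_1,\dots,P_s$ be integer forms of degrees $d_j\le d$, each having a shape. Suppose that for every
shape of degree at least $2$ that occurs, the forms of that shape are $M$-rich for all $M\le M_0$.
Then, for all real $\beta_j$,
$$
\Sigma:=\Big|\E\,e\Big(\sum_j\beta_jP_j(X_1,\dots,X_n)\Big)\Big|\ \ll\
\Big(\max_{j:\ d_j\ge2}Q_{B^{d_j}}(\beta_j)\Big)^{-K}.
$$
\end{lemma}

\pf Let $\Lambda_r$ be the largest $Q_{B^{d_j}}(\beta_j)$ among the forms of width $r$ and degree at
least $2$, and let $\Lambda_{>r}$ be the largest among those of greater width. An empty maximum is
$1$. We claim that, for $M\le M_0$,
\begin{equation}\label{step}
\Sigma\ \ll\ \Lambda_{>r}^{\,C}\,\Lambda_r^{-cM},
\end{equation}
where $C=C(s,M,d)$ and $c=c(\kappa,d)>0$.

We may assume that some $P_j$ attains $\Lambda_r$. Let $(a_1,\dots,a_r)$ be its shape, and let $V$ be
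the union of the sets of variables supplied by $M$-richness. The size of $V$ is bounded in terms of
$s$, $M$ and $d$. Fix the $X_i$ with $i\notin V$. Apply Lemma \ref{expand}, in the variables of $V$,
to each form of width greater than $r$. At the cost of a factor $O(\Lambda_{>r}^{s(2|V|+1)})$, these
forms are replaced by an arbitrary linear phase. We must show that the resulting average is
$O(\Lambda_r^{-cM})$.

Suppose that $r=1$, so that $a_1\ge2$. The average is then a product of one-variable averages over
$i\in V$. Let $\alpha_i$ be the coefficient of $x_i^{a_1}$ in the phase. For each of the $M$ disjoint
sets, Cramer's rule expresses a fixed nonzero multiple of $\beta_j$ as an integer combination of the
corresponding $\alpha_i$. By (\ref{heights}), the product of the $Q_{B^{a_1}}(\alpha_i)$ over that set
is $\gg\Lambda_1$. Lemma \ref{weyl} now gives the bound $O(\Lambda_1^{-\tau_2M})$.

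Suppose that $r\ge2$. Every monomial in the phase now has width at most $r$. So one that involves all
of $V_1,\dots,V_r$ contains exactly one variable from each, and no other variable. The sum of these
terms is $T(\xi_1,\dots,\xi_r)$, where $T$ is multilinear and
$$
\xi_t\ =\ (X_i^a)_{i\in V_t,\ 1\le a\le d}.
$$
Each other term omits some $V_t$, and so can be included in the factor $b_t$ of Lemma \ref{holder}. By
(\ref{flat}), that lemma applies with $L=O(1)$, the box $\Omega_t$ having side $2B^a$ in the
coordinate $(i,a)$.

Let $H_{t,l}$ be independent triangular variables of length $B^{a_t}$. Let $W_t$ equal
$\sum_{l\le M}H_{t,l}v_{t,l}$ in the coordinates with $a=a_t$, and $0$ in the others. Only forms of
the same shape as $P_j$ contribute to $T(W_1,\dots,W_r)$, and (\ref{rich}) gives
$$
T(W_1,\dots,W_r)\ =\ m\beta_j\sum_{l=1}^MH_{1,l}\cdots H_{r,l}.
$$
The $M$ terms are independent. By Lemmas \ref{triangular} and \ref{holder}, our average is
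$O(\Lambda_r^{-c_0M/(2k)^r})$. This proves (\ref{step}).

We now show by downward induction on $r$ that $\Sigma\ll\Lambda_{>r}^{-K}$ for any given $K$, provided
that $M_0$ is large enough. For $r=d$ this is trivial. Assume it for $r$, and choose $M$ with
$cM\ge2K$. Use the induction hypothesis with the exponent $\max(K,C(s,M,d))$, and multiply it by
(\ref{step}). This gives $\Sigma^2\ll\Lambda_r^{-2K}$, and we also have $\Sigma\ll\Lambda_{>r}^{-K}$. So
the assertion holds for $r-1$. The case $r=0$ is the lemma. \done

It remains to deduce (\ref{key}). Put $K(s)=R^2(2s+4)$. We construct a list $P_1,\dots,P_s$ satisfying
the hypothesis of Lemma \ref{system} with $K=K(s)$, such that each $F_i$ is a rational polynomial in
the $P_j$.

Start with the components of the $F_i$. If the hypothesis fails for the current list, apply Lemma
\ref{dichotomy} to a shape for which it fails. Remove one form that occurs in the resulting
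combination, and add the components of the new forms, scaled to have integer coefficients. The number
of forms added is bounded in terms of $s$, $\kappa$, $d$ and $R$. Each of them has a smaller pair
(degree, width), in lexicographic order, than the form removed. So the vector counting the forms of
each degree and width decreases in a well-ordering, and it has only finitely many possible successors.
By K\"onig's lemma the process stops, with $s\le s_0(\kappa,d,R)$. We take $n_0=s_0+1$.

Taking homogeneous parts, we have
$$
F_i\ =\ \sum_{j:\ d_j=d}\gamma_{ij}P_j\ +\ \Phi_i\big((P_j)_{d_j<d}\big),
$$
where $\Phi_i$ is homogeneous of degree $d$ when $P_j$ is given the weight $d_j$. The matrix
$(\gamma_{ij})$ has rank $R$. Otherwise, some nontrivial combination of the $F_i$ would be a sum of
products of two or more of the $P_j$. Its gradient would vanish wherever all the $P_j$ do, so its rank
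would be at most $s<n_0$.

By (\ref{heights}), the truth of (\ref{key}) is unaffected if we multiply the $F_i$ by a fixed positive
integer. So we may assume that the $\gamma_{ij}$ and the coefficients of the $\Phi_i$ are integers. Put
$Q=\max_iQ_{B^d}(\alpha_i)$. Apply Lemma \ref{expand} to each $e(\alpha_i\Phi_i)$, taking the values of
the $P_j$ as the variables, with $T_j\asymp B^{d_j}$ and $Y=B^d$. This gives
$$
|f(\alpha)|\ \ll\ Q^{R(2s+1)}\sup\Big|\E\,e\Big(\sum_j\beta_jP_j(X_1,\dots,X_n)\Big)\Big|,
$$
where $\beta_j=\sum_i\alpha_i\gamma_{ij}$ if $d_j=d$, and the supremum is over the other $\beta_j$.
Since $(\gamma_{ij})$ has a nonsingular $R\times R$ minor, Cramer's rule and (\ref{heights}) show that
$Q_{B^d}(\beta_j)\gg Q^{1/R}$ for some $j$ with $d_j=d$. By Lemma \ref{system},
$$
|f(\alpha)|\ \ll\ Q^{R(2s+1)-K(s)/R}\ =\ Q^{-3R}.
$$
This implies (\ref{key}), and Theorem \ref{main} follows.

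\end{document}
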